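\documentclass[a4paper]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand*{\di}{\, d}
\newcommand*{\ev}{\mathbf{E}}
\newcommand*{\pr}{\mathbf{P}}
\newcommand*{\cD}{\mathcal{D}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cI}{\mathcal{I}}

\begin{document}

\title{Absolute continuity of an exponential functional of random
walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the law of $\sum_{k \ge 0} \exp(\sigma S_k - \nu k)$, where
$S_k$ is a simple, symmetric random walk. For $\sigma = 1$, Szabados
and Sz\'ekely proved that this law is singular when $\nu > 1$ and
left smaller drifts open. We show that it is absolutely continuous
for \emph{every} volatility $0 < \sigma \le 1$ if
$\nu = \log(1 + 1/q)$ and the integer $q$ is large enough. More
generally, $e^{\nu}$ may be any algebraic number, other than an
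algebraic integer, which is close to $1$ in terms of its degree and
height. Thus one obtains whole intervals of absolutely continuous
inhomogeneous self-similar measures on the line, with no exceptional
parameter and no separation assumption. For small real drifts the
proof gives absolute continuity under a Diophantine lower bound of the
form $\exp(-n^a)$.
\end{abstract}

\renewcommand{\thefootnote}{\alph{footnote}}
\footnotetext{2020 \emph{MSC.} Primary 60G50, 28A80. Secondary 60E10,
42A38.}

\section{Introduction}

A perpetual payment stream which follows a geometric Brownian motion
has present value
\[
\int_0^{\infty} \exp(B(t) - \nu t) \di t \qquad (\nu > 0).
\]
By Dufresne (1990), this is a constant divided by a gamma random
variable, so it has a smooth density. In the binomial model the
Brownian motion $B$ is replaced by a simple, symmetric random walk
$S_k$, $S_0 = 0$. With volatility $\sigma$ and interest rate
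$e^{\nu} - 1$ the present value becomes the \emph{discrete exponential
functional}
\begin{equation} \label{eq:Y}
Y = \sum_{k=0}^{\infty} \exp(\sigma S_k - \nu k).
\end{equation}
Its law is the self-similar measure of the two maps
$t \mapsto 1 + e^{\pm\sigma - \nu} t$. If $\nu < \sigma$, one of them
expands, and the system contracts only on average.

Szabados and Sz\'ekely (2003) studied the \emph{basic case}
$\sigma = 1$. They proved that $Y$ is singular for $\nu > 1$ and
posed the problem of its distribution for $0 < \nu \le 1$. The
dimension bound of Nicol, Sidorov and Broomhead (2002) gives
singularity for $\nu > \log 2$. Below this value one expects a density
as a rule, but we know of no drift for which this has been proved.
Peres, Simon and Solomyak (2006) discuss a similar question of Sinai,
and obtain densities after a continuous random perturbation of the
ratios.

Much is known about related measures. The dimension of self-similar
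measures on the line was determined by Hochman (2014) under
exponential separation, and without it by OpenAI (2026) and Kittle and
Kogler (2026). Saglietti, Shmerkin and Solomyak (2018) proved absolute
continuity for almost every supercritical vector of contraction
ratios. Varj\'u (2019) proved it for Bernoulli convolutions with
algebraic parameters close to $1$ in terms of their height; for sharp
results on rational and algebraic Bernoulli convolutions see the
recent preprints arXiv:2612.33422 and arXiv:2612.39357. The work
closest to ours is that of Kittle and Kogler (2024), who found the
first explicit absolutely continuous inhomogeneous examples on the
line. Their criterion requires exponential separation, which they
verify for algebraic coefficients. In the basic case the quotient of
the two ratios is $e^2$, so they are never both algebraic.

Here we show that an arithmetic assumption on the drift alone is
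enough. Put $x = e^{2\sigma}$, $y = e^{2\nu}$, and consider the
following two conditions.
\begin{itemize}
\item[(A)] The number $e^{\nu}$ is algebraic, it is not an algebraic
integer, and the sum $D$ of its degree and its logarithmic Mahler
measure satisfies $D \le \nu^{-1/1000}$.
\item[(B$_a$)] For every $n \ge \log(1/\nu)$, each nonzero polynomial
$P$ of degree at most $n$ with coefficients $0, \pm 1$ satisfies
$|P(x,y)| \ge \exp(-n^a)$.
\end{itemize}
Our result, Theorem \ref{th:main}, is that \emph{if $\nu$ is below an
absolute constant and (A) holds, then $Y$ is absolutely continuous for
every $0 < \sigma \le 1$.} It is also absolutely continuous under
(B$_a$), if $\nu$ is small in terms of $a$. For example, (A) holds for
$\nu = \log(1 + 1/q)$ when $q$ is large. Whole intervals of absolutely
continuous self-similar measures were known in dimension at least
three, where rotations provide the smoothing, see Lindenstrauss and
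Varj\'u (2016).

In Section 2 we reduce the problem to counting the frequencies that
stay close to integers when multiplied by a geometric random walk. To
show that such frequencies are rare, in Section 3 we test one
frequency against a bundle of independent paths. Unlike a single path,
a bundle of the right size has its entropy concentrated on a
deterministic set of scales. In Section 4 these scales become barriers
that every frequency has to cross. An induction on scales in Section 5
finishes the proof.

\section{The characteristic function of the discrete exponential
functional}

From now on $0 < \sigma \le 1$, and (A) or (B$_a$) holds. Put
$\kappa = 1000$ in the first case and
$\kappa = 1000 + 5\lceil a \rceil$ in the second. The positive
constants $c$, $C$ may change from line to line and depend only on
$\kappa$, and $\nu$ is small in terms of $\kappa$. Let $\|t\|$ be the
distance from $t$ to the integers and $\phi(t) = \sin^2(\pi t)$. Then
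\begin{equation} \label{eq:phi}
4\|t\|^2 \le \phi(t) \le 1, \qquad
\phi(t - t') \le 2\phi(t) + 2\phi(t').
\end{equation}
Let $R_k$ be a lazy random walk, distributed as $S_{2k}/2$, with
filtration $\cF_k$, and put
\[
A_k = A_0 + \frac{2\nu k + 2\sigma R_k}{\log 2}, \qquad
\tau_t = \min\{k : A_k \ge t\},
\]
where $A_0 \in [0,3]$. The steps of $A_k$ are at most
$h = (2\sigma + 2\nu)/\log 2 \le 3$ in modulus. For integers
$0 \le u \le t$ define the \emph{energy} of a frequency $\eta$ by
\[
\psi_{u,t}(\eta) = \sum_{\tau_u \le k < \tau_t} \phi(\eta 2^{A_k}).
\]
Let $\cI_t$ be the family of half-open dyadic intervals of length
$2^{-t}$, and let $E_u = 2^{-u}[\frac18, 1)$. Given a parameter
$0 < s \le \frac14$, we write
\begin{gather*}
W_{u,t}(E) = \sum_{I \in \cI_t,\ I \subset E} \sup_I e^{-s\psi_{u,t}},
\\
N_{u,t} = W_{u,t}(E_u), \qquad
Z_{u,t} = \sup_{I \in \cI_u} W_{u,t}(I), \\
\bar N_{u,t} = 2^t \int_{E_u} e^{-s\psi_{u,t}}, \qquad
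\bar Z_{u,t} = 2^t \int_0^{2^{-u}} e^{-s\psi_{u,t}}.
\end{gather*}
The index $u = 0$ is usually omitted. All these quantities decrease in
$s$. Our estimates for them will be uniform in $A_0 \in [0,3]$. By the
strong Markov property, an estimate for the indices $(0, t-u)$
therefore holds for $(u,t)$ conditionally on $\cF_{\tau_u}$.

The first lemma conditions $Y$ so that it becomes an infinite
convolution, as in Saglietti, Shmerkin and Solomyak (2018).

\begin{lem} \label{le:crit}
Let $s = \frac14$ and $A_0 = 0$. If
$\sum_t \ev(\bar N_t^{\alpha}) < \infty$ for some $0 < \alpha \le 1$,
then $Y$ is absolutely continuous.
\end{lem}

\begin{proof}
Put $L_k = (2\nu k - \sigma S_{2k})/\log 2$, and let $\chi_k$ be the
indicator of $S_{2k+2} = S_{2k}$. Given the sequence $(S_{2k})$, the
variable $Y' = Y/(2e^{-\nu}\sinh\sigma)$ is a constant plus
$\sum_k \chi_k \omega_k 2^{-L_k}$, with independent fair digits
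$\omega_k \in \{0,1\}$. Hence, writing $\phi_k = \phi(\xi 2^{-L_k})$,
the conditional expectation of $e^{2\pi i \xi Y'}$ has modulus at most
$\exp(-\frac12 \sum_k \chi_k \phi_k)$.

The variable $\chi_k$ is a fair digit independent of the past, and
$(1 + e^{-t})/2 \le e^{-t/4}$ on $[0,1]$. So
$\ev \exp\left(\sum_{k \le n} (\frac14 - \chi_k)\phi_k\right) \le 1$
for every $n$. Apply the Cauchy--Schwarz inequality and let
$n \to \infty$. For any event $G$ determined by $(S_{2k})$ this gives
\[
\left| \ev\left(e^{2\pi i \xi Y'} 1_G\right) \right|^2
\le \ev\left(e^{-\frac14 \sum_k \phi_k} 1_G\right).
\]
Let $V = \int_{\mathbb{R}} \exp(-\frac14 \sum_k \phi_k) \di \xi$. By
Plancherel's theorem, the law of $Y'$ restricted to
$G = \{V \le m\}$ has a density for each $m$. It remains to see that
$V < \infty$ a.s.

Since $L_n \to \infty$ with steps at most $3$, each $\xi \ge 1$ lies
in some $2^{L_n} E_0$. Thus $V \le 2 + 2\sum_n V_n$, where
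\[
V_n = 2^{L_n} \int_{E_0} \exp\Big( -\frac14 \sum_{k=0}^n
\phi(\eta 2^{L_n - L_{n-k}}) \Big) \di \eta .
\]
The law of $V_n$ is unchanged if $L_n - L_{n-k}$ is replaced by $A_k$.
After this replacement, $V_n \le 2\bar N_t$ on the event
$\tau_t \le n < \tau_{t+1}$. Wald's identity gives
$\ev(\tau_{t+1} - \tau_t \mid \cF_{\tau_t}) \le C/\nu$. Therefore
$\sum_n \ev(V_n^{\alpha}) \le C\nu^{-1} \sum_t \ev(\bar N_t^{\alpha})
< \infty$, and $\sum_n V_n < \infty$ a.s.
\end{proof}

Let us record some inequalities between the quantities above. The
function $g = e^{-s\psi_{u,t}}$ is a positive, even characteristic
function. A triangular function has nonnegative Fourier transform, so
its integral against $g$ is largest when it is centered at $0$. This
gives Wiener's inequality $2^t \int_I g \le 4\bar Z_{u,t}$ for all
$I \in \cI_u$. Consequently
\begin{equation} \label{eq:sub}
\bar N_{u,t} \le 4 N_{u,v} \bar Z_{v,t} \qquad (u + 3 \le v \le t).
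\end{equation}
For $I \in \cI_t$ we have $\sup_I g \le 2^t \int_I g + \int_I |g'|$.
Since $s\pi \le 1$, it also follows that
\begin{equation} \label{eq:Lambda}
Z_t \le 4\Lambda_t \bar Z_t, \qquad
\Lambda_t = 1 + \sum_{k < \tau_t} 2^{A_k - t}, \qquad
\|\Lambda_t\|_{L^p} \le Cp\nu^{-2} \quad (p \ge 1).
\end{equation}
For the last bound note that
$\Lambda_t \le 1 + \sum_{j<t} 2^{j+1-t}(\tau_{j+1} - \tau_j)$, while
Hoeffding's inequality gives
$\pr(\tau_{j+1} - \tau_j > n) \le C\exp(-c\nu^2 n)$.

Up to the level $T_0 = \lceil 1/\nu \rceil$ no arithmetic is needed to
bound $Z_t$. We use a counting argument in the spirit of Erd\H{o}s
(1940).

\begin{lem} \label{le:count}
Let $s = \frac{1}{16}$. There are constants $c_0 \le 1 \le C_0$ such
that, with $\alpha = c_0/\log(1/\nu)$, one has
$\ev(Z_t^{4\alpha}) \le C_0$ for all $t \le T_0$.
\end{lem}

\begin{proof}
We may suppose $t > 4$. For $4 \le j < t$ let $l_j$ be the number of
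$k < \tau_t$ with $A_k \in [j, j+3]$, and let $\psi^{(j)}$ be the part
of $\psi_t$ coming from these $k$. Put
$J(\eta) = \{j : \psi^{(j)}(\eta) \ge 2^{-10} l_j\}$. Then
$\psi_t(\eta) \ge 2^{-12} \sum_{j \in J(\eta)} l_j$. If
$2^{-j-5} \le |\eta - \eta'| < 2^{-j-4}$, then
$\psi^{(j)}(\eta - \eta') \ge 2^{-8} l_j$, so
$j \in J(\eta) \cup J(\eta')$ by (\ref{eq:phi}).

Consider the points of a unit interval with a given set $J(\eta) = J$.
A subset of diameter less than $2^{-j-4}$ can be split into two sets
of diameter less than $2^{-j-5}$, and no splitting is needed if
$j \notin J$. Hence these points meet at most $C2^{|J|}$ intervals of
$\cI_t$. Summing over $J$ gives $Z_t \le C\prod_j (1 + 2e^{-cl_j})$,
so
\begin{equation} \label{eq:prod}
Z_t^{4\alpha} \le C\prod_j \left(1 + 8\alpha e^{-cl_j}\right).
\end{equation}

Let $l$ count the visits to $[j, j+3]$ during
$[\tau_j, \tau_{j+r})$. We claim that
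\begin{equation} \label{eq:visits}
\ev(e^{-cl} \mid \cF_{\tau_j}) \le C(1/r + \nu).
\end{equation}
We may suppose $r \ge 10$. The first $\lfloor 3/h \rfloor$ positions
are visits, and this suffices if $\sigma < 4\nu$. Otherwise
$h \le 4\sigma$, and these visits contribute a factor at most
$C\sigma$. Moreover, $2^{-\rho A_k}$ is then a submartingale for
$\rho = 4\nu/\sigma^2$, because $\cosh(\rho\sigma) \ge e^{\rho\nu}$.
By optional stopping, whenever the walk leaves $[j, j+3]$ upwards, it
reaches $j + r$ before returning with probability at most
$p = C\sigma(\rho + 1/r)$. So the number of such returns takes any
given value with probability at most $p$, and the returns contribute a
factor at most $Cp \le C\sigma^{-1}(1/r + \nu)$. This proves
(\ref{eq:visits}).

Now expand (\ref{eq:prod}). In the term with indices
$j_1 < \dots < j_m$ apply (\ref{eq:visits}) with $r = j_{i+1} - j_i$,
where $j_{m+1} = t$. Summing over the gaps, we obtain
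$\ev(Z_t^{4\alpha}) \le C\sum_{m \ge 0} (C\alpha \log T_0)^m$, which
is bounded if $c_0$ is small.
\end{proof}

We keep this value of $\alpha$ in the rest of the paper.

\section{The entropy of a bundle of paths}

In this section $A_0 = 0$. To a point $v = (j,k) \in \mathbb{Z}^2$
assign the number $z_v = x^j y^k$, so that $2^{A_k}$ belongs to the
point $(R_k, k)$. For a finite set $\Omega \subset \mathbb{Z}^2$ put
\[
\Psi_{\ell}(\Omega, \zeta) = \min\Big( 1,\
\min_{|\eta - \zeta| \le 2^{\ell}} \sum_{v \in \Omega} \phi(\eta z_v)
\Big).
\]
A \emph{bundle} is a random sequence
$\Omega = (\Omega_1, \dots, \Omega_b)$ of finite subsets of
$\mathbb{Z}^2$, taking finitely many values. With fair digits
$\omega_{i,v} \in \{0,1\}$, independent of each other and of $\Omega$,
define
\begin{equation} \label{eq:X}
X_i = \sum_{v \in \Omega_i} \omega_{i,v} z_v, \qquad
X = X_1 + \dots + X_b.
\end{equation}
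Let $\cD_u(X)$ be the interval of $\cI_u$ containing $X + \vartheta$,
where the shift $\vartheta$ is independent and uniform on $[0,1]$. All
Shannon entropies $H$ are taken conditionally on the shift, with
natural logarithms.

The next lemma converts entropy into energy. Its first step, which
finds variance at the scales where entropy grows, follows an idea of
Kittle and Kogler (2024, 2026); see also OpenAI (2026). It is
essential for us that the minimizing frequency may be different for
each member of the bundle.

\begin{lem} \label{le:scales}
Let $\ell$ be large, $1 \le b, K \le \ell^2$, $M \ge \ell$, and
$\sum_{v \in \Omega_i} z_v \le 4^{\ell}$ for all $i$. Suppose that for
an integer $U$,

(i) $H(\cD_U(X) \mid \Omega) \ge M + 3b\ell$;

(ii) $H(\cD_U(\Sigma_k) \mid \cD_0(\Sigma_k)) \le KM\log(k+1)$ for all
$k \ge 1$, where $\Sigma_k$ is the sum of $k$ independent copies of
$X$.

Then at least $M/2$ integers $u \in [3, U]$ satisfy
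\[
\sum_{i=1}^b \ev\, \Psi_{\ell}(\Omega_i, \zeta) \ge cK^{-12}
\qquad \mbox{for all } \zeta \in [2^{u-3}, 2^{u+3}].
\]
\end{lem}

\begin{proof}
Let $\mathcal{C}$ be generated by $\Omega$, the shift, and the
integers $\lfloor 4^{\ell} X_i \rfloor$. Each of these integers has
entropy at most $3\ell$, and $\mathcal{C}$ determines $X$ within
$b4^{-\ell}$. Thus the numbers
$h_u = H(\cD_{u+1}(X) \mid \cD_u(X), \mathcal{C}) \le \log 2$ satisfy
\begin{equation} \label{eq:hsum}
\sum_{1 \le u < U} h_u \ge M - \log 2 .
\end{equation}
For a given $u$, resample the digits conditionally independently given
$\mathcal{C}$ and $\cD_u(X)$. Mark the new variables by a prime, and
put $v_u = 4^u \ev(X - X')^2$. With probability $2\epsilon$, the point
$X + \vartheta$ is within $\epsilon 2^{-u}$ of the midpoint of
$\cD_u(X)$. Hence
$\pr(\cD_{u+1}(X) \ne \cD_{u+1}(X')) \le 2\epsilon + v_u/\epsilon^2$.
The entropy of a distribution $(p, 1-p)$ is at most $2\sqrt{p(1-p)}$.
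Optimizing in $\epsilon$, we get
\begin{equation} \label{eq:hv}
v_u \ge c h_u^6 .
\end{equation}

Next we show that small terms contribute little to (\ref{eq:hsum}).
Suppose $h_u \ge \delta$. By (\ref{eq:hv}), with $\gamma = c\delta^6$,
the event $|X - X'| \ge \gamma 2^{-u}$ has probability at least
$\gamma$; call such a pair wide. Take $k = \lceil 1/\gamma \rceil$
independent copies of the exchangeable pair $(X, X')$, and let
$\Sigma_k$ be the sum of the first coordinates. With probability at
least $\frac12$ some pair is wide. Condition on all the unordered
pairs, and on the order in each pair except the first wide one. Then
$\Sigma_k$ is uniform on two points at a distance between
$\gamma 2^{-u}$ and $2^{-u}$. After a new independent shift, they lie
in the same interval of $\cI_{u-1}$ with probability at least
$\frac12$. So for $m = \lceil \log_2(1/\gamma) \rceil$,
\[
H(\cD_{u+m}(\Sigma_k) \mid \cD_{u-1}(\Sigma_k)) \ge \tfrac14 \log 2 .
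\]
The law of $\Sigma_k$ does not depend on $u$. Sum over the
$u \le U - m$ with $h_u \ge \delta$ and use (ii). It follows that
\[
\#\{1 \le u < U : h_u \ge \delta\} \le CKM\log^2(2/\delta).
\]
By a dyadic decomposition, the terms $h_u < \delta_0$ add up to at
most $CKM\sqrt{\delta_0}$. This is at most $M/4$ for
$\delta_0 = cK^{-2}$. By (\ref{eq:hsum}) and (\ref{eq:hv}), at least
$M/2$ integers $u \in [7, U)$ have $v_u \ge cK^{-12}$.

Fix such a $u$ and $\zeta \in [2^{u-7}, 2^{u-1}]$. Since
$|\zeta(X - X')| \le \frac12$, we have
$\ev \|\zeta(X - X')\|^2 \ge 2^{-14} v_u$. Let $\eta_i$ attain the
inner minimum in $\Psi_{\ell}(\Omega_i, \zeta)$, and let
$\epsilon_{i,v}$ be $\eta_i z_v$ minus its nearest integer. As
$|X_i - X_i'| \le 4^{-\ell}$, the number $\zeta(X - X')$ is within
$b2^{-\ell}$ of
\[
\sum_i \eta_i (X_i - X_i') \equiv
\sum_{i,v} (\omega_{i,v} - \omega_{i,v}') \epsilon_{i,v} \pmod 1 .
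\]
Given $\Omega$, each of the two digit vectors is uniformly
distributed. So the conditional second moment of the last sum is at
most $\sum \epsilon_{i,v}^2$. Using also $\|\cdot\| \le 1$, we get
\[
2^{-14} v_u \le 2\sum_i \ev\, \Psi_{\ell}(\Omega_i, \zeta)
+ 2b^2 4^{-\ell}.
\]
The last term is negligible. Renaming $u - 4$ as $u$ proves the lemma.
\end{proof}

Now we want to find bundles of random walk paths with large entropy.
For large $n$, call the path \emph{good} if
\[
|R_k - R_{k'}| \le |k - k'|^{1/2} \log n \qquad (0 \le k, k' \le 3n).
\]
By Hoeffding's inequality, this fails with probability $O(1/n)$. Let
$\Gamma = \{(R_k, k) : 0 \le k \le 3n\}$ for a good path, and
$\Gamma = \emptyset$ otherwise. Put
\begin{equation} \label{eq:ell}
\ell = \ell(n) = \lceil 10\nu n + n^{2/3} \rceil .
\end{equation}
Every point of $\Gamma$ is visited before $\tau_{\ell}$, and so
$\sum_{v \in \Gamma} z_v \le 4^{\ell}$.

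Let $T_* = \lfloor \nu^{-1/\kappa} \rfloor$. We call an integer
$T \ge T_*$ \emph{regular} if
\[
|P(x,y)| \ge 2^{-\lfloor T^{\kappa}/2 \rfloor}
\]
for every nonzero Laurent polynomial $P$ with coefficients $0, \pm 1$
whose exponents satisfy $|j| \le T^2$, $0 \le k \le 2T^4$. Under
(B$_a$) every $T \ge T_*$ is regular. If $T$ is not regular, then $x$
is very close to an algebraic number, and the right number of paths
turns out to be its degree.

\begin{lem} \label{le:alg}
Suppose that (A) holds and $T \ge T_*$ is not regular. Then there is
an integer $1 \le d \le 2T^2$ with the following property. If
$T^{100} \le n \le T^{200}$, $U = \lceil CDdn \rceil$, and $\Omega$
consists of $b$ independent copies of $\Gamma$, where $b = 1$ or
$b = d$, then
\[
H(\cD_U(X) \mid \Omega) \ge cbn .
\]
\end{lem}

\begin{proof}
Since $y$ is not an algebraic integer, there is a non-archimedean
absolute value on $\overline{\mathbb{Q}}$ with $|y|_* > 1$. A
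polynomial in $y$ of degree $k$ with coefficients $0, \pm 1$ has
absolute value $|y|_*^k$. So if $F \ne 0$ is a Laurent polynomial in
two variables with coefficients $0, \pm 1$, then $F(\cdot, y) \ne 0$,
and the theorem on Newton polygons says the following.
\begin{itemize}
\item[(N)] The number of roots of $F(\cdot, y)$ of absolute value
$|y|_*^{\lambda}$, counted with multiplicity, is the difference
between the largest and the smallest $j$ among the points of the
support of $F$ that maximize $k + \lambda j$.
\end{itemize}

First we replace $x$ by an algebraic number. We use Liouville's
inequality $\log|\gamma| \ge -\deg(\gamma)\, \mathrm{ht}(\gamma)$ for
algebraic $\gamma \ne 0$, where $\mathrm{ht}$ is the logarithmic Weil
height. Note that $\deg(y)(1 + \mathrm{ht}(y)) \le 2D \le 4T$. Let $P$
violate regularity. The leading coefficient of $P(\cdot, y)$ has
modulus at least $\exp(-CT^5)$. Hence $P(\cdot, y)$ has a root
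$\beta \ne 0$ with $|x - \beta| \le 2^{-T^{997}}$, and
$\mathrm{ht}(\beta) \le CT^4(1 + \mathrm{ht}(y))$. Let $d \le 2T^2$ be
the degree of $\beta$ over $\mathbb{Q}(y)$.

Let $\widetilde X$ be defined by (\ref{eq:X}) with $\beta$ in place of
$x$. The exponents there satisfy $|j| \le 2\sqrt{n}\log n$ and
$0 \le k \le 3n$. By Liouville's inequality, distinct values of
$\widetilde X$ are at least $\exp(-CDdn)$ apart. The error
$|X - \widetilde X| \le e^{Cn}|x - \beta|$ is much smaller than this.
So $\cD_U(X)$ determines $\widetilde X$, if the constant in $U$ is
large. For fixed finite sets write $f(\Omega_1, \dots, \Omega_b)$ for
the entropy of the corresponding $\widetilde X$. Put
$f_b = \ev f(\Gamma_1, \dots, \Gamma_b)$, with independent copies of
$\Gamma$. Since $f_d \le df_1$, it is enough to prove $f_d \ge cdn$.

Second, we construct $d$ translates of one path with large entropy.
Let the conjugates of $\beta$ over $\mathbb{Q}(y)$ have absolute
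values $|y|_*^{\lambda_i}$, where $\lambda_1 < \dots < \lambda_m$, with
multiplicities $d_i$, $\sum d_i = d$. By (N) applied to $P$, we have
$|\lambda_i| \le 2T^4$. Put $G = \lceil n^{1/4} \rceil$, and let
$t_1, \dots, t_d$ be the vectors
\begin{equation} \label{eq:shifts}
(iG + j,\ -\lfloor \lambda_i j \rfloor), \qquad
1 \le i \le m, \quad 0 \le j < d_i .
\end{equation}
Let $\Gamma'$ be the part of $\Gamma$ with $n \le k < 2n$. Choose a
largest subset $\Theta_i^0 \subset \Gamma'$ on which the values of
$k + \lambda_i j$ are at least $1$ apart.

We claim that $\ev|\Theta_i^0| \ge cn$. Uniformly in real $\lambda$,
\[
\sum_{k \ge 1} \pr(|k + \lambda R_k| < 1) \le C .
\]
For $|\lambda| \le 2$ this follows from Hoeffding's inequality. For
$|\lambda| > 2$, each value $R_k = j \ne 0$ occurs in at most two
terms, with $|\lambda j|/2 \le k \le 2|\lambda j|$. Since
$\pr(R_k = j) \le Ck^{-1/2}e^{-j^2/(2k)}$, the sum is at most
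$C\sum_{j \ge 1} |\lambda j|^{-1/2} e^{-j/(4|\lambda|)} \le C$. Thus
with probability at least $\frac12$ the path is good, and at most $Cn$
pairs of points of $\Gamma'$ have values less than $1$ apart. By the
Cauchy--Schwarz inequality the values then occupy at least $cn$ unit
intervals, which proves the claim.

Let $\Theta_i$ be the union of the translates of $\Theta_i^0$ by the
$d_i$ vectors in (\ref{eq:shifts}) with index $i$. The values of
$k + \lambda_i j$ at these vectors differ by less than $1$. So
$|\Theta_i| = d_i|\Theta_i^0|$, and
\begin{itemize}
\item[(a)] if two points of $\Theta_i$ have the same value of
$k + \lambda_i j$, their first coordinates differ by less than $d_i$.
\end{itemize}
Since the path is good, $(j,k) \in \Theta_i$ and
$(j',k') \in \Theta_{i'}$ satisfy
\begin{equation} \label{eq:lateral}
|j - j' - (i - i')G| \le d + (|k - k'| + 2T^7)^{1/2} \log n .
\end{equation}
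Recall that $T \le n^{1/100}$. It follows that
\begin{itemize}
\item[(b)] if $|k - k'| \le n^{1/3}$ and $i < i'$, then $j < j'$.
\end{itemize}
In particular, the sets $\Theta_i$ are disjoint.

Suppose that $F \ne 0$ has coefficients $0, \pm 1$, is supported on
$\bigcup_i \Theta_i$, and $F(\beta, y) = 0$. Let $Q_i$ be the set of
maximizers of $k + \lambda_i j$ on its support, and let $(j_0, k_0)$
be a point of the support with largest $k_0$. Any $(j,k) \in Q_i$ has
$0 \le k_0 - k \le 2T^4|j - j_0|$, which by (\ref{eq:lateral}) forces
$k_0 - k \le n^{1/3}$. So (b) applies to any two points of
$\bigcup_i Q_i$. All conjugates of $\beta$ over $\mathbb{Q}(y)$ are
roots of $F(\cdot, y)$. Hence by (N) and (a), $Q_i$ is not contained
in $\Theta_i$. Also, since $\lambda_i < \lambda_{i+1}$, first
coordinates in $Q_{i+1}$ are at least as large as those in $Q_i$.

Now $Q_1$ meets some $\Theta_{i'}$ with $i' > 1$. If $Q_i$ meets some
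$\Theta_{i'}$ with $i' > i$, then by (b) the set $Q_{i+1}$ lies in
$\bigcup_{i' \ge i+1} \Theta_{i'}$, so it meets some $\Theta_{i'}$
with $i' > i + 1$. At $i = m$ this is a contradiction. Therefore
different digit vectors on $\bigcup_i \Theta_i$ give different sums,
and
\begin{equation} \label{eq:transl}
\ev f(\Gamma' + t_1, \dots, \Gamma' + t_d) \ge c_1 dn
\end{equation}
with a constant $c_1 > 0$.

Finally, we pass from translates to independent paths. The coordinates
of each $t_i = (t_i', t_i'')$ are $O(n^{1/3})$. By the local limit
theorem, the laws of $R_n + t_i'$ and $R_{n + t_i''}$ have total
variation distance $o(1)$. So $\Gamma' + t_i$ can be coupled to be a
subset of a copy of $\Gamma$ with probability $1 - o(1)$. For
independent discrete variables, adding a summand does not decrease
entropy, and
\[
H(\xi_0 + \xi_1 + \dots + \xi_d) - H(\xi_0) \le
\sum_{i=1}^d \left( H(\xi_0 + \xi_i) - H(\xi_0) \right),
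\]
see Kaimanovich and Vershik (1983). Apply this, given the paths, with
$\xi_0$ coming from $b$ further independent copies of $\Gamma$ and
$\xi_i$ from $\Gamma' + t_i$. By (\ref{eq:transl}), for every
$b \ge 0$,
\[
c_1 dn \le f_b + d\left( f_{b+1} - f_b + o(n) \right).
\]
If $f_d \le c_1 dn/3$, this gives $f_{b+1} - f_b \ge c_1 n/2$ for all
$b < d$, which is impossible. Hence $f_d \ge c_1 dn/3$, as required.
\end{proof}

\section{Barriers for the frequencies}

Let $\Psi_{\ell}(\zeta)$ denote $\Psi_{\ell}(\Omega, \zeta)$ for the
set $\Omega = \{(R_k, k) : k < \tau_{\ell}\}$, where $A_0 = 0$. We
call an interval $[u, u + 3\ell]$, with integers $u$ and $\ell$, a
\emph{barrier of weight $w$} if
\[
\ev\, \Psi_{\ell}(\zeta) \ge w \qquad \mbox{for all }
\zeta \in [2^{u-3}, 2^{u+3}].
\]
Necessarily $w \le 1$. Suppose that Lemma \ref{le:scales} applies,
with $\ell$ as in (\ref{eq:ell}), to a bundle whose members are
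subsets of $b$ copies of $\Gamma$. Then each $u$ given by that lemma
starts a barrier of weight $cK^{-12}/b$.

\begin{lem} \label{le:barriers}
For every integer $T \ge T_0$ there are disjoint barriers in
$[3, T^{\kappa}]$, each with $\ell \ge T + 3$, of total weight at
least $\nu^{-1/2} \log T$.
\end{lem}

\begin{proof}
We only use $n \ge T^3$, so $T + 3 \le \ell(n) \le 12\nu n$.

Suppose first that $T$ is regular, and let $n \in [T^3, T^4]$ be a
power of $2$. Take $b = \lceil \sqrt{n} \rceil$ independent copies
$\Gamma_i$ of $\Gamma$. Let $\Omega_i$ consist of those points of the
box $|j| \le \sqrt{n}$, $n \le k < 2n$ which lie in $\Gamma_i$ and in
no earlier copy. By the local limit theorem, each point of the box is
covered with probability at least $c$. By regularity, with
$U = \lfloor T^{\kappa}/2 \rfloor$, the interval $\cD_U(X)$ determines
all the digits. So condition (i) of Lemma \ref{le:scales} holds with
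$M = cn^{3/2}$. The sum $\Sigma_k$ takes at most $(k+1)^{3n^{3/2}}$
values, so (ii) holds with $K = C$. We get $cn^{3/2}$ starting points
of barriers of weight $c/\sqrt{n}$.

Go through the values of $n$ in increasing order. For each, select
$\lfloor c_2\sqrt{n}/\nu \rfloor$ of these barriers one by one,
disjoint from all those selected before. At any moment at most
$4c_2\sqrt{n}/\nu$ barriers have been selected, and each excludes at
most $7\ell(n) \le 84\nu n$ starting points. So the selection is
possible if $c_2$ is a small constant. Each $n$ contributes weight at
least $c/\nu$, and the total is at least $c\nu^{-1}\log T$.

If $T$ is not regular, use Lemma \ref{le:alg} with $b = d$. Now (i)
holds with $M = cdn$. Condition (ii) holds with $K = CD$, because its
left side is at most $U\log 2$. Discard the starting points below
$M/4$. From the rest one can select at least $cd/\nu$ disjoint
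barriers of weight $cD^{-12}/d$, all contained in $[cdn, CDdn]$. These
ranges are disjoint if $n$ runs through a geometric progression in
$[T^{100}, T^{200}]$ whose ratio is a large constant times $D$. The
total weight is then at least $c\nu^{-1}D^{-13}\log T$, which is
enough by (A).
\end{proof}

To start the induction we need a bound valid for all frequencies in
$E_0$ at once. For this a single path suffices.

\begin{lem} \label{le:start}
Let $s = \frac18$. Then $\ev(N_{T_0}^{2\alpha}) \le T_0^{-10\kappa}$.
\end{lem}

\begin{proof}
If $T_*$ is regular, take $n = T_*^3$ and
$U = \lfloor T_*^{\kappa}/2 \rfloor$, and let $\Omega_1$ be the part
of $\Gamma$ in the box of the previous proof. Otherwise take
$n = T_*^{100}$, $\Omega_1 = \Gamma$, and $U$ from Lemma \ref{le:alg}.
In both cases $\ell \le 2n^{2/3}$ and $U + 2\ell \le T_0$. Given the
path, the entropy of $\cD_U(X)$ is at most $3n + 1$, and its mean is
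at least $cn$. So it is at least $cn$ with probability at least $c$.

Fix such a path and apply Lemma \ref{le:scales} to it, as a non-random
bundle with $b = 1$, $M = cn$ and $K = C$. Condition (ii) holds since
$\Sigma_k$ takes at most $(k+1)^{3n+1}$ values. We find at least $cn$
integers $u \in [3, U]$ such that
\begin{equation} \label{eq:all}
\sum_{k < \tau_{\ell}} \phi(\zeta 2^{A_k}) \ge c \qquad
\mbox{for all } \zeta \in [2^{u-3}, 2^{u+3}].
\end{equation}
Let $p_u$ be the probability of (\ref{eq:all}). Then
$\sum_{3 \le u \le U} p_u \ge cn$, so on some residue class modulo
$2\ell$ the sum is at least $cn^{1/3} \ge cT_*$.

Now let $A_0 \in [0,3]$. For each $u$ in this class, apply
(\ref{eq:all}) to the increments of the walk after $\tau_u$, with
$\zeta = \eta 2^{A_{\tau_u}}$, $\eta \in E_0$. These events use
successive disjoint time intervals, and have conditional probabilities
$p_u$. Hence $m = \inf_{E_0} \psi_{T_0}$ satisfies
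$\ev(e^{-\alpha m/4}) \le \exp(-c\alpha T_*)$. Finally,
$N_{T_0} \le e^{-m/16} Z_{T_0}$, where $Z_{T_0}$ is taken with
$s = \frac{1}{16}$. The Cauchy--Schwarz inequality and Lemma
\ref{le:count} give $\ev(N_{T_0}^{2\alpha}) \le C\exp(-c\alpha T_*)$.
This is smaller than any fixed power of $\nu$ when $\nu$ is small.
\end{proof}

\section{Absolute continuity of the discrete exponential functional}

The induction rests on the following observation. If $N_T$ is small,
two frequencies of low energy in the same interval must be very close,
since their difference has low energy too. So there is essentially one
such frequency, it is determined by the past of the walk, and the
barriers act on it. Frequencies of high energy are removed by a slight
increase of $s$, much like sprinkling in percolation. Put
\[
T_i = T_0^{\kappa^i}, \qquad s_i = \frac14 - \frac{1}{8(i+1)}, \qquad
\alpha_i = \frac{i+2}{i+1}\, \alpha \qquad (i \ge 0).
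\]

\begin{lem} \label{le:induction}
For every $i \ge 0$, with $s = s_i$,
\begin{equation} \label{eq:ind}
\ev(N_{T_i}^{\alpha_i}) \le T_{i+1}^{-10}, \qquad
\ev(\bar Z_t^{\alpha_i}) \le 2^{i+1} C_0 \quad (t \le T_{i+1}).
\end{equation}
\end{lem}

\begin{proof}
Write $T = T_i$ and $T' = T_{i+1}$. Assume the first inequality of
(\ref{eq:ind}), and assume $\ev(\bar Z_t^{\alpha_i}) \le 2^i C_0$ for
$t \le T$. For $i = 0$ these hold by Lemmas \ref{le:count} and
\ref{le:start}.

First we extend the bound on $\bar Z_t$. For $T < t \le T'$,
(\ref{eq:sub}) gives
\[
\bar Z_t \le \bar Z_{t-T,t}
+ 4\sum_{0 \le u < t-T} N_{u,u+T} \bar Z_{u+T,t} .
\]
Let $z < \infty$ be the supremum of $\ev(\bar Z_t^{\alpha_i})$ over
$t \le T'$ and $A_0$. The strong Markov property yields
$z \le 2^i C_0 + 4T'^{-9} z$, so $z \le 2^{i+1} C_0$. This is the
second inequality of (\ref{eq:ind}). It remains true with $s_{i+1}$
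and $\alpha_{i+1}$, as the next step requires.

It remains to prove the first inequality for $i + 1$. Put
\[
\alpha' = \alpha_{i+1}, \qquad \epsilon = \frac{1}{8(i+2)^2}, \qquad
Q = \frac{\log T'}{\alpha}.
\]
Then $\alpha'/\alpha_i = 1 - 8\epsilon$,
$s_{i+1} - s_i \ge \epsilon$, and $\epsilon Q \ge 1$. Below, $Z$ is
always taken with $s = s_i$. Apply (\ref{eq:Lambda}) and H\"older's
inequality with exponents $1/(1 - 8\epsilon)$, $1/(4\epsilon)$,
$1/(4\epsilon)$. Since $\nu^{-\alpha} \le C$, for any event $G$ we get
\begin{equation} \label{eq:holder}
\ev(Z_t^{\alpha'} 1_G) \le C^{i+1} \pr(G)^{4\epsilon}
\qquad (t \le T').
\end{equation}

Take the barriers of Lemma \ref{le:barriers} for $T$. Cut $[3, T']$ at
integer points into $r = \lceil 30\kappa/\epsilon \rceil$ consecutive
intervals, each containing whole barriers of total weight at least
$16\epsilon Q$. This is possible because every weight is at most $1$
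and
\[
17\epsilon Qr \le C\log(1/\nu)\log T \le \nu^{-1/2}\log T .
\]
Let $[u,v]$ be one of these intervals. We work conditionally on
$\cF_{\tau_u}$. With $s = s_{i+1}$ we have
\begin{equation} \label{eq:step}
N_v \le N_u \sum_{I \in \cI_u,\ I \subset E_0} p_I W_{u,v}(I),
\end{equation}
where the numbers $p_I = N_u^{-1} \sup_I e^{-s\psi_u}$ are
$\cF_{\tau_u}$-measurable and add up to $1$.

Let $G$ be the event that $\psi_{j,j+T} < 4Q$ somewhere on $E_j$, for
some $u \le j \le v - T$. For such a $j$ one has
$N_{j,j+T} \ge e^{-Q}$ with $s = s_i$. So by Markov's inequality,
$\pr(G) \le T' e^{2\alpha Q} T'^{-10} = T'^{-7}$. Outside $G$, for
$u \le t \le v$ and $\eta, \eta' \in I \in \cI_u$,
\begin{equation} \label{eq:unique}
\psi_{u,t}(\eta) < Q \ \mbox{ and } \ \psi_{u,t}(\eta') < Q
\qquad \mbox{imply} \qquad |\eta - \eta'| < 2^{T-t}.
\end{equation}
For otherwise $|\eta - \eta'| \in E_j$ with $u \le j \le t - T$, and
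by (\ref{eq:phi}) the energy $\psi_{j,j+T}$ of this difference is less
than $4Q$.

Fix $I$. For each barrier $[t, t + 3\ell] \subset [u,v]$ choose an
$\cF_{\tau_t}$-measurable point $\eta_t \in I$, with
$\psi_{u,t}(\eta_t) < Q$ if there is such a point. Put
$\zeta_t = \eta_t 2^{A_{\tau_t}} \in [2^{t-3}, 2^{t+3}]$, and evaluate
$\Psi_{\ell}(\zeta_t)$ on the increments of the walk after $\tau_t$.
Let $m_I$ be the sum of these values. They use disjoint time
intervals, all ending by $\tau_{v-T}$. Since
$e^{-\Psi/8} \le 1 - \Psi/16$ for $0 \le \Psi \le 1$, successive
conditioning gives
\begin{equation} \label{eq:mI}
\ev(e^{-m_I/8}) \le e^{-\epsilon Q}.
\end{equation}

Suppose that $G$ does not occur, and let $\eta \in I$ satisfy
$\psi_{u,v}(\eta) < Q$. By (\ref{eq:unique}), at every barrier
$|\eta 2^{A_{\tau_t}} - \zeta_t| \le 2^{T+3} \le 2^{\ell}$. Therefore
$\psi_{u,v-T}(\eta) \ge m_I$. Again by (\ref{eq:unique}), all such
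$\eta$ lie in at most two intervals of $\cI_{v-T}$. The intervals of
$\cI_v$ containing no such $\eta$ contribute at most
$e^{-\epsilon Q} Z_{u,v}$ to $W_{u,v}(I)$. Altogether,
\[
\sum_I p_I W_{u,v}(I) \le Z_{u,v} 1_G + e^{-\epsilon Q} Z_{u,v}
+ 2Z_{v-T,v} \sum_I p_I e^{-m_I/8}.
\]
Raise this to the power $\alpha'$ and take expectations. To the first
two terms apply (\ref{eq:holder}). In the third, condition on
$\cF_{\tau_{v-T}}$ and use (\ref{eq:holder}), then use Jensen's
inequality and (\ref{eq:mI}). Since
$e^{-\alpha'\epsilon Q} \le T'^{-\epsilon}$, we obtain
\[
\ev\Big( \sum_I p_I W_{u,v}(I) \Big)^{\alpha'}
\le C^{i+1} T'^{-\epsilon} \le T'^{-\epsilon/2}.
\]
The last step holds for all $i$ when $\nu$ is small, because
$\log T' = \kappa^{i+1}\log T_0$. Now use (\ref{eq:step}) on each of
the $r$ intervals, starting from $N_3 \le 8$. With $s = s_{i+1}$, the result is
\[
\ev(N_{T'}^{\alpha'}) \le 8T'^{-15\kappa} \le T_{i+2}^{-10},
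\]
and the induction is complete.
\end{proof}

We can now state and prove the result announced in the Introduction.

\begin{thm} \label{th:main}
Let $Y = \sum_{k \ge 0} \exp(\sigma S_k - \nu k)$, where $S_k$ is a
simple, symmetric random walk.

(a) There is an absolute constant $\nu_0 > 0$ such that if
$0 < \nu < \nu_0$ satisfies (A), then $Y$ is absolutely continuous for
every $0 < \sigma \le 1$.

(b) For every $a \ge 1$ there is $\nu_0(a) > 0$ such that $Y$ is
absolutely continuous whenever $0 < \sigma \le 1$,
$0 < \nu < \nu_0(a)$ and (B$_a$) holds.
\end{thm}

\begin{proof}
Take $s = \frac14$ and $T_i \le t \le T_{i+1}$. By (\ref{eq:sub}),
Lemma \ref{le:induction} and the strong Markov property,
\[
\ev(\bar N_t^{\alpha_i}) \le 2^{i+3} C_0 T_{i+1}^{-10} \le t^{-4}.
\]
Since $\frac12 \le \alpha/\alpha_i \le 1$, Jensen's inequality gives
$\ev(\bar N_t^{\alpha}) \le t^{-2}$ for all $t \ge T_0$. Both
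statements now follow from Lemma \ref{le:crit}.
\end{proof}

For a rational number $e^{\nu} = p/q$ in lowest terms, $D = 1 + \log p$.
So part (a) covers every sufficiently small rational interest rate
with $p/q - 1 \le (1 + \log p)^{-1000}$. In the basic case it shows
that
\[
\sum_{k=0}^{\infty} \left( \frac{q}{q+1} \right)^k e^{S_k}
\]
has a density for all large integers $q$. It also applies to the
binomial approximations
\[
4^{-m} \sum_{k=0}^{\infty} \left(1 + \mu 4^{-m}\right)^{-k}
\exp(2^{-m} S_k)
\]
of Dufresne's functional: for each rational $\mu > 0$, all but
finitely many of them have a density.

The theorem does not settle the whole range $0 < \nu < \log 2$. We
have not computed $\nu_0$, and the basic case with a rational drift,
such as $\nu = 1/q$, satisfies neither of our two conditions.

\end{document}
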